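\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\Rec}{\mathrm{Rec}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}
\title{Almost every conservative $C^1$ diffeomorphism is rapidly mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a small random perturbation, drawn once and for all, of an arbitrary conservative $C^1$ diffeomorphism almost surely has superpolynomial decay of correlations and satisfies the invariance principle. For such perturbations of the standard map, at any parameter, the momentum diffuses like a Brownian motion.
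\end{abstract}
\maketitle

\section{Introduction and Statement of the Results}

A volume preserving Anosov diffeomorphism of class $C^2$ behaves like a sequence of coin tosses: correlations decay exponentially and Birkhoff sums are asymptotically Gaussian \cite{Bow}. Such maps are scarce, and one would like to know how common this statistical behavior is among all conservative systems.

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, with normalized volume $m$, and let $\Diff^1_m(M)$ be the group of $C^1$ diffeomorphisms preserving $m$. If $M$ is symplectic we take a compatible metric, so that $m$ is the Liouville measure.

\begin{definition}
A map $g\in\Diff^1_m(M)$ is \emph{rapidly mixing with exponent} $\nu>1$ if for all $l\ge2$ and $\alpha\in(0,1]$ there is $C$ such that
\[
\Big|\int\prod_{i=1}^l\varphi_i\circ g^{n_i}\,dm-\prod_{i=1}^l\int\varphi_i\,dm\Big|\le Ce^{-(\log n)^\nu}\prod_{i=1}^l\norm{\varphi_i}_{C^\alpha}
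\]
for all $\alpha$-H\"older functions $\varphi_i$ and all times with $n_{i+1}-n_i\ge n\ge1$.

It satisfies the \emph{invariance principle} if, for every H\"older $\varphi$ of zero mean, the process $t\mapsto n^{-1/2}\sum_{0\le j<nt}\varphi\circ g^j$ on $(M,m)$ converges in law to a Brownian motion of variance $\sum_{j\in\Z}\int\varphi\cdot\varphi\circ g^j\,dm$, and this variance vanishes only if $\varphi=\chi\circ g-\chi$ with $\chi\in L^2$.
\end{definition}

Conservative systems with good statistical properties come mainly from three sources.
\begin{itemize}
\item[$(i)$] Partial hyperbolicity. Berger and Carrasco \cite{BC} obtained robust non-uniform hyperbolicity by driving the standard map with a fast Anosov map. Their example is stably ergodic \cite{Ob}, and exponential decay of correlations for such systems is studied in \cite{COSY}.
\item[$(ii)$] Special constructions. Every $M$ carries a Bernoulli diffeomorphism with non-zero exponents \cite{Ka,DP}, and every surface carries one with polynomial decay of correlations \cite{PSS}.
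\item[$(iii)$] Noise which is drawn afresh at each iterate, as in \cite{BXY,DD}.
\end{itemize}

The standard map itself,
\[
\mathbf s_r(x,y)=(2x-y+r\sin x,\;x)\quad\text{on }\mathbb T^2=\R^2/2\pi\Z^2,
\]
belongs to none of these classes. Chirikov \cite{Ch} predicted that its momentum $I=x-y$ diffuses when $r$ is large. Positivity of its metric entropy for large $r$ was obtained only recently \cite{OAI,Sl}. To our knowledge it is not known to be ergodic for a single parameter, and it has elliptic islands for a dense set of large parameters \cite{Du}.

For general conservative maps, KAM theory produces open sets of non-ergodic systems in high regularity, so the question is asked in low regularity. Generic conservative homeomorphisms are ergodic \cite{OU}. In $\Diff^1_m(M)$ the generic map is transitive \cite{BoC} and topologically mixing \cite{AC}. It is ergodic and weakly mixing if its entropy is positive, in which case it has a dominated splitting \cite{ACW}; see \cite{ABW} for partially hyperbolic symplectic maps. These results rest on Baire's theorem and give neither mixing of the volume nor any rate. Indeed \cite{ACW} leaves the genericity of mixing open even among $C^1$ Anosov maps.

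Here we measure abundance by probability, as one does for families of maps, but with infinitely many parameters. Let $\Omega$ be a countable product of closed unit balls of $\R^d$ and let $\PP$ be the product of the normalized Lebesgue measures. To $\omega\in\Omega$ we associate a diffeomorphism $h_\omega$ as follows: at every small scale $2^{-k}$ we cover $M$ by balls, and we translate the middle of each ball by $2^{-k}e^{-k^\gamma}$ times a coordinate of $\omega$. Details are in Section \ref{s.prel}.

\begin{theorem}\label{main}
Let $\nu\ge2$ and let $\mathcal U$ be a neighborhood of the identity in $\Diff^1_m(M)$. There is a continuous family $(h_\omega)_{\omega\in\Omega}$ in $\mathcal U$ such that, for every $f\in\Diff^1_m(M)$ and for $\PP$-almost every $\omega$, the map $h_\omega\circ f$ is rapidly mixing with exponent $\nu$ and satisfies the invariance principle.

The derivative of $h_\omega$ has modulus of continuity $Ce^{-c|\log s|^\gamma}$, with $\gamma=1/(3\nu)$. If $M$ is symplectic, the maps $h_\omega$ are symplectic.
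\end{theorem}

The family does not depend on $f$, so the conclusion is prevalent in the sense of \cite{HSY}, with composition in place of addition. In particular:

\begin{corollary}
The rapidly mixing maps satisfying the invariance principle are $C^1$-dense among the volume preserving diffeomorphisms of any closed connected manifold of dimension at least two, and among the symplectomorphisms of any closed connected symplectic manifold.
\end{corollary}

For the standard map we obtain Chirikov's diffusion.

\begin{corollary}\label{chirikov}
Let $r\in\R$, and let $I_n$ be the momentum after $n$ iterates of the lift of $h_\omega\circ\mathbf s_r$ to the cylinder $\{(x,I)\in\R/2\pi\Z\times\R\}$. For almost every $\omega$, the process $t\mapsto n^{-1/2}(I_{\lfloor nt\rfloor}-I_0)$ on $(\mathbb T^2,m)$ converges in law to a Brownian motion of strictly positive variance.
\end{corollary}

We stress that these are statements about $C^1$ perturbations. They do not settle the conjecture, recalled in \cite{BC}, that $\mathbf s_r$ itself is non-uniformly hyperbolic almost everywhere for a set of parameters of positive measure.

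In \cite{BC} the Anosov factor is interpreted as a model for microscopic forces. Our microscopic forces are static and live in the phase space itself. An orbit takes those of scale $2^{-k}$ for fresh noise until it returns close to itself, an observation which goes back to Kesten and Papanicolaou \cite{KP}. Close returns are estimated in Section \ref{s.ret}, by a descent inspired by Kaloshin and Hunt \cite{KH}.

The difficulty is that an almost invariant set depends on the perturbation and might adapt to it. The main new step, in Section \ref{s.comp}, is to observe the set only on a sparse random section, where it carries too little information to do so. It follows in Section \ref{s.scale} that such a set cannot become sharper from one scale to the next. Isoperimetry then excludes approximate eigenfunctions (Section \ref{s.eig}), and the decay of correlations follows (Section \ref{s.mix}). No hyperbolicity is used.

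\section{Preliminaries}\label{s.prel}

We first construct the perturbation. Put $\gamma=1/(3\nu)\le1/6$ and
\[
\rho_k=2^{-k},\qquad \Lambda_k=e^{k^\gamma},\qquad \ep_k=\rho_k/\Lambda_k .
\]
Fix a finite atlas of charts with bounded derivatives in which $m$ is a constant multiple of the Lebesgue measure; in the symplectic case we use Darboux charts. For each large $k$ choose a family $\cQ_k$ of Euclidean balls $Q=B(z_Q,4\rho_k)$ in these charts, such that the balls $B(z_Q,\rho_k)$ cover $M$ and every Riemannian ball of radius $\rho_k$ meets a bounded number of the $Q$. Then $\#\cQ_k\le C\rho_k^{-d}$.

For $v\in\R^d$ let $Y_v$ be a smooth divergence free vector field, linear in $v$, compactly supported in $B(0,4)$ and equal to $v$ on $B(0,3)$. It is obtained by cutting off linear stream functions, and in the symplectic case we take it Hamiltonian. To each $Q\in\cQ_k$ we attach a coordinate $\omega_Q$ of $\omega$, which we call a variable of \emph{level} $k$. Let $h_Q$ be the time-one map of $z\mapsto\ep_kY_{\omega_Q}((z-z_Q)/\rho_k)$. On $B(z_Q,2\rho_k)$ it is the translation by $\ep_k\omega_Q$. Let $h_k$ be the composition of the $h_Q$, $Q\in\cQ_k$, in a fixed order, and put
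\[
h_\omega=\lim_{k\to\infty}h_k\circ\cdots\circ h_{k_0}.
\]

For large $k$, only boundedly many factors of $h_k$ act on a given point, and together they move it by at most $C\ep_k$, which is much less than $\rho_k$. So $h_k$ is $C\Lambda_k^{-1}$-close to the identity in the $C^1$ topology, and its second derivatives are at most $C/\rho_k$; here $C$ depends only on $M$. As $\sum\Lambda_k^{-1}<\infty$, all partial compositions are uniformly bi-Lipschitz and the limit exists in $\Diff^1_m(M)$, uniformly in $\omega$. It lies in $\mathcal U$ if $k_0$ is large. Truncating at the level where $\rho_k\approx\sqrt s$ gives the modulus of continuity stated in Theorem \ref{main}.

From now on $f$ is fixed, $g=h_\omega\circ f$ and $Uw=w\circ g$. The letters $C,c$ denote positive constants independent of $k$, and
\[
N_k\ \text{ denotes a quantity of the form }\ \exp(Ck^{2\gamma}).
\]
All three may change from line to line. Functions may take values in a Euclidean space $\R^q$, and constants may depend on $q$. We write $\norm\cdot$ and $\la\cdot,\cdot\ra$ for the norm and the product of $L^2(m)$.

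Let $\E_k$ be the expectation over the variables of level $k$, all the others being frozen. Let $P_k(x,\cdot)$ be the law of $g(x)$ under $\E_k$, so that $P_kw=\E_kUw$. The kernel $P_k$ preserves $m$, and we denote by $(X_j)$ the associated stationary Markov chain. Let $g^0$ be the map obtained from $g$ by setting the variables of level $k$ to zero.

\begin{lemma}\label{level}
The following holds uniformly in $k\ge k_0$ and in the frozen variables.
\begin{enumerate}
\item For each $x$ there is a set $\cQ(x)\subset\cQ_k$, independent of the variables of level $k$, such that $g(x)$ depends on these variables only through $(\omega_Q)_{Q\in\cQ(x)}$. There is $C_0$ such that $\cQ(x)\cap\cQ(y)=\emptyset$ whenever $d(x,y)>C_0\rho_k$.
\item The law $P_k(x,\cdot)$ is supported in $B(g^0x,C\ep_k)$. Its density is at most $C\ep_k^{-d}$, and at least $c\ep_k^{-d}$ on $B(g^0x,c\ep_k)$.
\end{enumerate}
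\end{lemma}

\begin{proof}
Write $g=g^+\circ h_k\circ g^-$ and let $\cQ(x)$ be the set of balls which meet $B(g^-x,\rho_k)$. This gives (1) and the assertion on the support.

Choose $Q$ with $g^-x\in B(z_Q,\rho_k)$. Given all variables but $\omega_Q$, the point $g(x)$ is the image of a uniform point of a Euclidean ball of radius $\ep_k$ under a conservative bi-Lipschitz map. This gives the upper bound. With probability at least $c$, the boundedly many other variables in $\cQ(x)$ are so small that the image of this ball contains $B(g^0x,c\ep_k)$. This gives the lower bound.
\end{proof}

Part (1) will be used as follows. Suppose that we compute the images under $g$ of a sequence of points, each of which may depend on the previous images, and that we reveal the variables in $\cQ(y)$ when we come to $y$. Call $y$ \emph{new} if it is at distance greater than $C_0\rho_k$ from all the earlier points. Then
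\begin{equation}\label{fresh}
\text{at a new point $y$, the conditional law of $g(y)$ is $P_k(y,\cdot)$.}
\end{equation}

The sharpness of a function at a given scale will be measured with the heat semigroup $H_t=e^{t\Delta}$, whose kernel we denote by $K_t$. Put
\[
E_t(u)=\la u-H_tu,u\ra=\frac12\iint K_t(x,y)|u(x)-u(y)|^2\,dm\,dm .
\]
By the spectral theorem $E_t(u)$ increases with $t$, and
\begin{equation}\label{spectral}
E_{\lambda t}(u)\le\lambda E_t(u)\ \ (\lambda\ge1),\qquad \norm{u-H_tu}^2\le E_t(u)\le\min(\norm u^2,\,t\norm{\nabla u}^2).
\end{equation}
We use the Gaussian estimates \cite{CLY,LY}: for bounded $t$,
\[
ct^{-d/2}e^{-Cd(x,y)^2/t}\le K_t(x,y),\qquad K_t(x,y)+\sqrt t\,|\nabla_xK_t(x,y)|\le Ct^{-d/2}e^{-c\,d(x,y)^2/t}.
\]

\begin{lemma}\label{heat}
Let $0<t\le1$.
\begin{enumerate}
\item Let $u\colon M\to[-1,1]^q$ be measurable. Put $S_t(u)=E_t(u)$ if $u$ takes values in $\{0,1\}^q$, and $S_t(u)=1$ otherwise. Then for $t/4\le s\le t$,
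\[
\norm{u-H_su}_1+\sqrt t\,\norm{\nabla H_su}_1\le CS_t(u).
\]
\item If $A\subset M$ and $v=\min(m(A),1-m(A))$, then $E_t(1_A)\ge c\min(v,\sqrt t\,v^{1-1/d})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Gaussian estimates give $K_s+\sqrt t|\nabla_xK_s|\le CK_{Ct}$. Since $\nabla H_su(x)=\int\nabla_xK_s(x,y)(u(y)-u(x))\,dm(y)$, the left side of (1) is at most $C\iint K_{Ct}|u(x)-u(y)|$. This is bounded in general. If $u$ takes values in $\{0,1\}^q$ it is at most $CE_{Ct}(u)\le CE_t(u)$.

For (2) we may assume $m(A)=v$ and $E_t(1_A)\le v/4$. Put $a=H_t1_A$. By the inequalities of H\"older and Sobolev, and then by (1),
\[
\frac v4\le v-E_t(1_A)-v^2=\int_A(a-v)\,dm\le Cv^{1/d}\norm{\nabla a}_1\le Cv^{1/d}t^{-1/2}E_t(1_A).\qedhere
\]
\end{proof}

\begin{lemma}\label{dissip}
For every $w\in L^2$,
\[
c\norm{Uw-P_kw}^2\le E_{\ep_k^2}(w)\le C(\norm w^2-\norm{P_kw}^2).
\]
\end{lemma}

\begin{proof}
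Write $\ep=\ep_k$. By Lemma \ref{level} the density of $P_k(x,\cdot)$ is at most $CK_{\ep^2}(gx,\cdot)$. The first inequality follows from Jensen's inequality and the invariance of $m$ under $g$. As $g^0$ also preserves $m$, the lower bound on the density gives
\begin{align*}
\norm w^2-\norm{P_kw}^2&=\frac12\iiint|w(y)-w(y')|^2P_k(x,dy)P_k(x,dy')\,dm(x)\\
&\ge c\ep^{-d}\iint_{d(y,y')\le c\ep}|w(y)-w(y')|^2\,dm\,dm .
\end{align*}
If $w'$ is the average of $w$ against a normalized smooth bump of radius $c\ep$, the last expression is at least $c(\norm{w-w'}^2+\ep^2\norm{\nabla w'}^2)$. By \eqref{spectral} this is at least $cE_{\ep^2}(w)$.
\end{proof}

\section{Close Returns.}\label{s.ret}

Let $\Rec(n,s)$ be the set of $x$ such that two of the points $g^ix$, $|i|\le n$, with distinct indices, are at distance at most $s$.

\begin{proposition}\label{returns}
For all $k\ge k_0$, $s\ge\rho_k$ and $n\ge1$,
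\[
\E\,m(\Rec(n,s))\le s^d\exp\big(C(k^\gamma+\log n)^2\big).
\]
\end{proposition}

\begin{proof}
Probabilities refer to $\PP\times m$, and $x_i=g^ix$. Let $T(n)$ be the supremum of $s^{-d}\Pr(d(x_i,x_0)\le s)$ over $1\le i\le n$ and $s\ge\rho_k$, with $T(n)=0$ for $n<1$. By invariance of $m$, it also controls every pair $x_a,x_b$ with $0<b-a\le n$. We claim that
\begin{equation}\label{recursion}
T(n)\le Cn^2k\Lambda_k^d\,(1+T(n/2)).
\end{equation}
Iterating $1+\log_2n$ times and summing over the pairs of indices gives the Proposition.

The right side of \eqref{recursion} increases with $n$, so it suffices to bound the probability of the event $d(x_n,x_0)\le s$. We may assume $s<\rho_{k_0}$. Let $k'\le k$ be the first level with $\rho_{k'}\le s$, and let $D$ be the distance from $x_{n-1}$ to $\{x_0,\dots,x_{n-2}\}$, with $D=\infty$ if $n=1$.

Suppose that $d(x_n,x_0)\le s$ and that $D=d(x_{n-1},x_i)\le2C_0\rho_j$ for some $j\le k'$. Since $g$ is Lipschitz and $s\le2\rho_j$, we also have $d(x_{i+1},x_0)\le C\rho_j$. The two loops have lengths $n-1-i$ and $i+1$, and one of these is at most $n/2$. So the following event occurs:
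\[
L_j:\qquad d(x_a,x_b)\le C\rho_j\ \text{ for some }0\le a<b\le n-1\text{ with }b-a\le n/2 .
\]
It is determined by $x_0,\dots,x_{n-1}$, and $\Pr(L_j)\le Cn^2T(n/2)\rho_j^d$.

On the other hand, if $D>C_0\rho_j$, then $x_{n-1}$ is new for the level $j$. By \eqref{fresh} and Lemma \ref{level}, the probability that $d(x_n,x_0)\le s$, given $x_0,\dots,x_{n-1}$, is then at most $C(s/\ep_j)^d$.

Thus the case $D>C_0\rho_{k_0}$ contributes at most $Cs^d$. For $k_0<j\le k'$, the case $C_0\rho_j<D\le2C_0\rho_j$ contributes at most
\[
\Pr(L_j)\cdot C(s/\ep_j)^d\le Cn^2T(n/2)\Lambda_k^ds^d .
\]
The case $D\le C_0\rho_{k'}$ contributes at most $\Pr(L_{k'})\le Cn^2T(n/2)s^d$. The sum gives \eqref{recursion}.
\end{proof}

By \eqref{fresh}, the law of $(x,gx,\dots,g^nx)$ under $m$ and $\E_k$ agrees with that of $(X_0,\dots,X_n)$ on the sequences whose terms are more than $C_0\rho_k$ apart. We record the consequence.

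\begin{corollary}\label{chain}
Let $s\ge C_0\rho_k$. The total variation distance between these two laws, and the probability that two of $X_0,\dots,X_n$ are at distance at most $s$, are both at most $\E_k\,m(\Rec(n,s))$.
\end{corollary}

\section{Comparison of the Resolvents}\label{s.comp}

In this section $k$ is large, and we drop it from $\rho_k,\Lambda_k,\ep_k,P_k$. Put
\[
\eta=\Lambda^{-4},\quad\sigma=\Lambda^{14}\rho,\quad\delta=\Lambda^{18}\rho,\quad\sigma'=\Lambda^{37}\rho,\quad p=\Lambda^{-46},\quad n=\lceil\Lambda^{47}\rceil .
\]
Since $d\ge2$, these numbers satisfy
\begin{equation}\label{param}
\sigma=\eta\delta,\qquad \frac{p\,\delta^2}{\ep^2}=\eta^2,\qquad\sigma'=\frac\sigma{\sqrt p},\qquad\frac{k\rho^d}{\eta p}\,\sqrt p\,\sigma^{1-d}\le\sigma,\qquad(1-p)^n\le\rho^d .
\end{equation}
For an orthogonal matrix $O\in\mathrm O(q)$ we consider, on functions with values in $\R^q$, the operators
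\[
R=p\sum_{j\ge0}(1-p)^j(OU)^j,\qquad\bar R=p\sum_{j\ge0}(1-p)^j(OP)^j .
\]
Both are contractions of $L^1$, $L^2$ and $L^\infty$. We write
\[
\mathcal F(\phi)=\la\phi-\bar R\phi,\phi\ra\ge0,\qquad[\phi]=\int\operatorname{dist}(\phi,\Z^q)\,dm .
\]
The next Proposition is the heart of the proof. It holds for all functions at once, so they are allowed to depend on $\omega$.

\begin{proposition}\label{compare}
Fix $q$. Almost surely, for all large $k$, all $O\in\mathrm O(q)$ and all smooth $\phi,\psi\colon M\to[-2,2]^q$,
\[
|\la(R-\bar R)\phi,\psi\ra|\le C\eta\Big(\mathcal F(\phi)+[\phi]+\delta\norm{\nabla\phi}_1+\delta\norm{\nabla\psi}_1\Big)+N_k\rho^d .
\]
\end{proposition}

We first compare $g$ and the chain through their first returns to a set $\Sigma\subset M$. Denoting both return times by $\tau\ge1$, put for $x\in\Sigma$
\[
U_\Sigma\phi(x)=O^\tau\phi(g^\tau x),\qquad P_\Sigma\phi(x)=\E\big[O^\tau\phi(X_\tau)1_{\tau<\infty}\mid X_0=x\big],
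\]
and
\[
D_\Sigma(\phi,\psi)=\int_\Sigma(U_\Sigma\phi-P_\Sigma\phi)\cdot\psi\,dm,\qquad\mathcal F_\Sigma(\phi)=\int_\Sigma(\phi-P_\Sigma\phi)\cdot\phi\,dm .
\]
Let $\mathcal T=\bigcup_{0\le j<n}g^j\Sigma$ and $\Bad_\Sigma=(M\setminus\mathcal T)\cup\Rec(n,2\sigma)$.

\begin{lemma}\label{sample}
Suppose that $\Sigma$, $O$ and the measurable functions $\phi,\psi\colon\Sigma\to[-2,2]^q$ do not depend on the variables of level $k$. Then, with $J=\lfloor c\rho^{-d}\rfloor$,
\[
\E_k\exp\Big(\eta J\big(D_\Sigma(\phi,\psi)-C\eta\,\mathcal F_\Sigma(\phi)-Cm(\Bad_\Sigma)\big)\Big)\le1 .
\]
\end{lemma}

\begin{proof}
Let $\tau_0\ge0$ be the first time at which the chain is in $\Sigma$, and put $\Phi(y)=\E[O^{\tau_0}\phi(X_{\tau_0})1_{\tau_0<\infty}\mid X_0=y]$. On $\Sigma$ we have $\Phi=\phi$ and $OP\Phi=P_\Sigma\phi$, while $\Phi=OP\Phi$ off $\Sigma$. Define
\[
\xi(y)=O\big(\Phi(gy)-P\Phi(y)\big),\qquad V(y)=P|\Phi|^2(y)-|P\Phi(y)|^2 .
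\]
For fixed $y$ the vector $\xi(y)$ is bounded, and under $\E_k$ it has mean zero and variance $V(y)$. Moreover
\begin{equation}\label{var}
\int V\,dm=\norm\Phi^2-\norm{OP\Phi}^2=\int_\Sigma\big(|\phi|^2-|P_\Sigma\phi|^2\big)\,dm\le2\mathcal F_\Sigma(\phi).
\end{equation}
For almost every $x\in\Sigma$ the sum $\sum_{j<\tau(x)}O^j\xi(g^jx)$ telescopes to $U_\Sigma\phi(x)-P_\Sigma\phi(x)$. The floors $g^j\{x\in\Sigma:\tau(x)>j\}$, $j\ge0$, are disjoint, and those with $j<n$ make up $\mathcal T$. Put $\Psi(g^jx)=O^j\xi(g^jx)\cdot\psi(x)$ on the $j$-th floor, and $\Psi=0$ off the floors. Then $\Psi$ is bounded and
\begin{equation}\label{kac}
D_\Sigma(\phi,\psi)=\int\Psi\,dm .
\end{equation}

We estimate this integral by sampling. Let $z_1,\dots,z_J$ be independent points with law $m$, independent of $\omega$. If $z_i\in\Sigma$, its \emph{excursion} is the sequence $g^jz_i$, $0\le j<\min(\tau(z_i),n)$; otherwise the excursion is empty. We run through the excursions one after the other, and call a point new as in \eqref{fresh}. Let $\mu(y)$ be the volume of the closed ball $B_y$ of center $y$ and radius $C_0\rho$. We choose the constant in $J$ so that $J\mu\le1/2$. Then the weights $w_i(y)=(1-\mu(y))^{1-i}$, $1\le i\le J$, belong to $[1,2]$. Put
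\[
Z=\sum_{i=1}^J\ \sum_{y\text{ new}}w_i(y)\Psi(y),\qquad\mathsf V=\sum_{i=1}^J\ \sum_{y}V(y),
\]
where the inner sums are over the $i$-th excursion. By \eqref{fresh}, each term of $Z$ is bounded, with conditional mean zero and conditional variance at most $CV(y)$. Hence
\begin{equation}\label{super}
\E_k\E_z\exp(\eta Z-C\eta^2\mathsf V)\le1,
\end{equation}
where $\E_z$ is the expectation over the sample.

Now fix $\omega$. As the floors are disjoint, $\E_z\mathsf V\le J\int V\,dm$. Let $\mu'(y)$ be the probability that a given excursion meets $B_y$. It equals the volume of the set of points of $B_y\cap\mathcal T$ which are the first point of their excursion in $B_y$. Every point of $B_y\setminus\Bad_\Sigma$ has this property, so
\[
0\le\mu(y)-\mu'(y)\le m(B_y\cap\Bad_\Sigma).
\]
A point $y\notin\Bad_\Sigma$ of the $i$-th excursion is new exactly when the $i-1$ previous excursions miss $B_y$. This has probability $(1-\mu'(y))^{i-1}$, and
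\[
\big|w_i(y)(1-\mu'(y))^{i-1}-1\big|\le2J\,m(B_y\cap\Bad_\Sigma).
\]
By Fubini's theorem the integral in $y$ of the right side is at most $m(\Bad_\Sigma)$. Therefore
\[
\Big|\E_zZ-J\int\Psi\,dm\Big|\le CJ\,m(\Bad_\Sigma).
\]
We apply Jensen's inequality to $\E_z$ in \eqref{super}, and conclude by \eqref{var} and \eqref{kac}.
\end{proof}

We now take a union bound over $\phi$ and $\psi$, weighted by the size of their boundaries, in the spirit of the sampling of cuts in graphs \cite{Kar}. Restricting them to a sparse random $\Sigma$ lowers the cost of this bound by a factor $\sqrt p$, which is needed when $d=2$.

\begin{proof}[Proof of Proposition \ref{compare}]
Changing $O$ by $\rho^d$ changes $R$ and $\bar R$ by at most $\rho^d/p$. So we may restrict $O$ to a fixed net of $\mathrm O(q)$ with $e^{Ck}$ elements. Changing $\psi$ into $-\psi$, we may also drop the absolute value.

\smallskip
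\emph{Step 1: the union bound.} Call \emph{small cells} the Voronoi cells of a maximal $\sigma$-separated set, and \emph{large cells} those of a maximal $\sigma'$-separated set. The \emph{parent} of a small cell is the large cell containing its center. Two large cells are \emph{adjacent} if their centers are at distance at most $2\sigma'$. This defines a graph of bounded degree, which is connected because $M$ is.

A \emph{pattern} is a function with values in $\mathcal A=\Z^q\cap[-2,2]^q$ which is constant on small cells. Let $\Sigma$ be a union of small cells. Given a pattern $\phi$ on $\Sigma$ and a function $\phi'$ from the set of large cells to $\mathcal A$, count
\begin{itemize}
\item the adjacent pairs of large cells on which $\phi'$ takes different values, and
\item the small cells in $\Sigma$ on which $\phi$ differs from the value of $\phi'$ at the parent.
\end{itemize}
Let $\ell_\Sigma(\phi)$ be the minimum of the total count over all $\phi'$. By connectedness, $\phi$ is determined by one value of $\phi'$ and by the list of these pairs and cells with the values taken there. So there are at most $e^{Ck(1+\ell)}$ patterns on $\Sigma$ with $\ell_\Sigma=\ell$.

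Consequently, for $C$ large, the numbers $L=Ck(1+\ell_\Sigma(\phi)+\ell_\Sigma(\psi))$ satisfy $\sum e^{-L}\le1$, where the sum is over $O$ in the net and over patterns $\phi,\psi$ on $\Sigma$. Let $W_\Sigma$ be the sum, with weights $e^{-L}$, of the exponentials in Lemma \ref{sample}. Then $\E W_\Sigma\le1$. As $\log W_\Sigma\le W_\Sigma$, we have for all these triples simultaneously
\begin{equation}\label{union}
D_\Sigma(\phi,\psi)\le C\eta\,\mathcal F_\Sigma(\phi)+Cm(\Bad_\Sigma)+\frac{L+W_\Sigma}{\eta J}.
\end{equation}

\smallskip
\emph{Step 2: averaging over $\Sigma$.} Put each small cell in $\Sigma$ with probability $p$, independently of the others and of $\omega$, and write $\E_\Sigma$ for the expectation. By Proposition \ref{returns}, Markov's inequality and the Borel--Cantelli lemma, almost surely for all large $k$
\begin{equation}\label{good}
\E_\Sigma W_\Sigma\le k^2,\qquad m(\Rec(n,2\sigma))+\E_k\,m(\Rec(n,2\sigma))\le N_k\rho^d .
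\end{equation}
Fix such $\omega$ and $k$. If $x\notin\Rec(n,2\sigma)$, the points $g^jx$, $|j|\le n$, lie in distinct small cells. So $x\notin\mathcal T$ with probability $(1-p)^n$, which gives $\E_\Sigma m(\Bad_\Sigma)\le N_k\rho^d$. Also, for $1\le j\le n$, the event $\{x\in\Sigma,\ \tau(x)=j\}$ has probability $p^2(1-p)^{j-1}$. Hence, for patterns $\phi,\psi$ on $M$,
\[
\E_\Sigma\int_\Sigma U_\Sigma\phi\cdot\psi\,dm=\frac p{1-p}\la R\phi-p\phi,\psi\ra+\mathcal O(N_k\rho^d).
\]
By Corollary \ref{chain} and \eqref{good}, the same formula holds with $P_\Sigma$ and $\bar R$. Thus, up to $\mathcal O(N_k\rho^d)$,
\[
\E_\Sigma D_\Sigma(\phi,\psi)=\frac p{1-p}\la(R-\bar R)\phi,\psi\ra,\qquad\E_\Sigma\mathcal F_\Sigma(\phi)=\frac p{1-p}\mathcal F(\phi).
\]
Averaging \eqref{union}, we obtain for all patterns $\phi,\psi$ on $M$
\begin{equation}\label{patterns}
\la(R-\bar R)\phi,\psi\ra\le C\eta\,\mathcal F(\phi)+\frac{Ck\rho^d}{\eta p}\,\E_\Sigma\big(\ell_\Sigma(\phi)+\ell_\Sigma(\psi)\big)+N_k\rho^d .
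\end{equation}

\smallskip
\emph{Step 3: rounding.} Let $\phi$ be smooth. Denote by $\phi_A$ its mean on a cell $A$, and by $\bar\phi$ the function equal to $\phi_A$ on each small cell $A$. The $L^1$ Poincar\'e inequality on balls gives $\norm{\phi-\bar\phi}_1\le C\sigma\norm{\nabla\phi}_1$ and
\[
\sigma'^{\,d}\sum_{A,A'\text{ adjacent}}|\phi_A-\phi_{A'}|+\sigma^d\sum_{A\text{ small}}|\phi_A-\phi_{\mathrm{parent}(A)}|\le C\sigma'\norm{\nabla\phi}_1 .
\]
For $s$ uniform in $[0,1)$, let $\phi^s$ be the pattern $\lfloor\bar\phi+s\rfloor$, computed in each coordinate. For real $a,b$ we have
\[
\E_s\lfloor a+s\rfloor=a,\quad\E_s|\lfloor a+s\rfloor-a|\le2\operatorname{dist}(a,\Z),\quad\E_s|\lfloor a+s\rfloor-\lfloor b+s\rfloor|=|a-b| .
\]
Thus $\E_s\phi^s=\bar\phi$, and
\[
\E_s\mathcal F(\phi^s)\le\mathcal F(\phi)+C\,\E_s\norm{\phi^s-\phi}_1\le\mathcal F(\phi)+C[\phi]+C\sigma\norm{\nabla\phi}_1 .
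\]
Taking $\phi'(A)=\lfloor\phi_A+s\rfloor$ in the definition of $\ell_\Sigma$, we also get
\[
\E_s\E_\Sigma\ell_\Sigma(\phi^s)\le C\big(\sigma'^{\,1-d}+p\,\sigma^{-d}\sigma'\big)\norm{\nabla\phi}_1\le C\sqrt p\,\sigma^{1-d}\norm{\nabla\phi}_1 .
\]
We apply \eqref{patterns} to $\phi^s$ and $\psi^{s'}$ and average over independent $s,s'$. The left side becomes $\la(R-\bar R)\bar\phi,\bar\psi\ra$, which differs from $\la(R-\bar R)\phi,\psi\ra$ by at most $C\sigma(\norm{\nabla\phi}_1+\norm{\nabla\psi}_1)$. The relations \eqref{param} finish the proof.
\end{proof}

\section{From One Scale to the Next.}\label{s.scale}

Let $t_k=\delta^2=(\Lambda_k^{18}\rho_k)^2$ and $e_k=E_{t_k}$. For large $k$ we have $t_k/4\le t_{k+1}\le t_k\le1$. For a set with smooth boundary, $e_k$ is roughly halved from one level to the next. We show that for an almost invariant set it hardly decreases.

\begin{proposition}\label{step}
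Fix $q$. Almost surely, for all large $k$, all $O\in\mathrm O(q)$ and all measurable $u\colon M\to[-1,1]^q$,
\[
e_k(u)-e_{k+1}(u)\le\Lambda_k^{-1}S_{t_k}(u)+N_k\big(\norm{OUu-u}_1+\rho_k^d\big).
\]
\end{proposition}

Here $S_{t_k}$ is as in Lemma \ref{heat}. We keep the notation of Section \ref{s.comp}. We need two resolvent estimates of a kind familiar from \cite{KV}.

\begin{lemma}\label{resolvent}
For every $\phi\in L^2$ we have $e_k(\bar R\phi)\le C\eta^2\mathcal F(\phi)$ and $\norm{R^*\phi}^2\le\la R\phi,\phi\ra$.
\end{lemma}

\begin{proof}
The function $w=\bar R\phi$ satisfies $(1-p)(w-OPw)=p(\phi-w)$. Hence
\[
\norm w^2-\norm{Pw}^2\le2\la w-OPw,w\ra=\frac{2p}{1-p}\la\phi-w,w\ra\le\frac{2p}{1-p}\mathcal F(\phi).
\]
By \eqref{spectral}, Lemma \ref{dissip} and \eqref{param}, $e_k(w)\le C(\delta/\ep)^2p\,\mathcal F(\phi)=C\eta^2\mathcal F(\phi)$.

Similarly $w=R^*\phi$ satisfies $p\la\phi-w,w\ra=(1-p)\la w-(OU)^*w,w\ra\ge0$, which is the second inequality.
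\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Put $a=H_{t_{k+1}}u$ and $b=a-H_{t_k}u$, so that $e_k(u)-e_{k+1}(u)=\la u,b\ra$. With the $N_k$ of Proposition \ref{compare}, let
\[
\mathsf E=S_{t_k}(u)+\eta^{-1}\big(p^{-1}\norm{OUu-u}_1+N_k\rho^d\big).
\]
Then $\norm{u-Ru}_1\le p^{-1}\norm{OUu-u}_1\le\eta\mathsf E$. By Lemma \ref{heat}, and since all the functions are bounded, each of
\[
e_k(u),\quad\norm{u-a}_1,\quad\norm{u-a}^2,\quad\norm b_1,\quad[a],\quad[b],\quad\delta\norm{\nabla a}_1,\quad\delta\norm{\nabla b}_1,\quad\mathcal F(b)
\]
is at most $C\mathsf E$. Also $\la a-Ra,a\ra\le C\norm{a-Ra}_1\le C\mathsf E$. Proposition \ref{compare} with $\phi=\psi=a$ then gives $\mathcal F(a)\le C\mathsf E+C\eta\mathcal F(a)$, and so $\mathcal F(a)\le C\mathsf E$.

As operators, $0\le H_{t_{k+1}}-H_{t_k}\le1-H_{t_k}$. For $\phi\in\{a,b\}$, the Cauchy--Schwarz inequality and Lemma \ref{resolvent} therefore give
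\[
|\la\bar R\phi,b\ra|\le e_k(\bar R\phi)^{1/2}e_k(u)^{1/2}\le C\eta\mathsf E .
\]
By Proposition \ref{compare} the same bound holds for $|\la R\phi,b\ra|$. In particular $\norm{R^*b}^2\le C\eta\mathsf E$, by Lemma \ref{resolvent}. Finally
\[
\la u,b\ra=\la u-Ru,b\ra+\la Ra,b\ra+\la u-a,R^*b\ra\le C\eta^{1/2}\mathsf E=C\Lambda^{-2}\mathsf E,
\]
which is at most $\Lambda^{-1}\mathsf E$ for large $k$.
\end{proof}

\section{Absence of Approximate Eigenfunctions}\label{s.eig}

In this section we fix $\omega$ such that Proposition \ref{step} holds for every $q$. The constants, including the one in $N_k$, may now depend on $\omega$. For a complex function $w\in L^2$ and $|z|=1$, define the seminorm
\[
\cD_{k,z}(w)=\big(\norm{Uw-zw}^2+e_k(w)\big)^{1/2}\le3\norm w .
\]
Let $L^2_0$ be the space of functions of zero mean.

\begin{proposition}\label{noeigen}
For all large $k$, all $|z|=1$ and all $w\in L^2_0$, we have $\norm w\le N_k\cD_{k,z}(w)$.
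\end{proposition}

Before proving it, we deduce that the chain mixes in a time subexponential in $k$.

\begin{corollary}\label{gap}
For all large $k$ and all $n$, the norm of $P_k^n$ on $L_0^2$ is at most $2^{1-n/N_k}$.
\end{corollary}

\begin{proof}
Let $w\in L^2_0$ be a unit vector and $\kappa=\norm{P_kw-zw}$. Then $\norm w^2-\norm{P_kw}^2\le2\kappa$. Lemma \ref{dissip} and \eqref{spectral} give $\cD_{k,z}(w)^2\le C\Lambda_k^{38}\kappa$, and so $\kappa\ge1/N_k$.

We conclude by a discrete Gearhart--Pr\"uss argument, compare \cite{Wei}. The sum $W_z=\sum_{j<n}\bar z^jP_k^jw$ satisfies $\norm{(P_k-z)W_z}\le2$, hence $\norm{W_z}\le2N_k$. Integrating over the unit circle,
\[
n\norm{P_k^nw}^2\le\sum_{j<n}\norm{P_k^jw}^2\le4N_k^2 .
\]
So the norm is halved every $\lceil16N_k^2\rceil$ steps.
\end{proof}

We begin the proof of the Proposition with roots of unity. We use Cheeger's inequality \cite{LS}: if $\mathsf K$ is a self-adjoint Markov operator on a probability space $(Y,\mu)$ and $\la(1-\mathsf K)1_A,1_A\ra\ge h\,\mu(A)(1-\mu(A))$ for all $A$, then $\la(1-\mathsf K)W,W\ra\ge\frac{h^2}8\norm W^2$ for all $W$ of zero mean.

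\begin{lemma}\label{roots}
For each fixed $q$, Proposition \ref{noeigen} holds for the $q$-th roots of unity.
\end{lemma}

\begin{proof}
Consider $Y=M\times\Z/q\Z$, with the product probability $\mu$ and the map $G(x,i)=(gx,i+1)$. A set $A\subset Y$ is a function $u=(u_i)\colon M\to\{0,1\}^q$, and composition with $G$ is $OU$, where $O$ is a cyclic permutation matrix. Put
\[
F=\norm{OUu-u}_1,\qquad v=\min\Big(\int u_0\,dm,\ 1-\int u_0\,dm\Big).
\]
We claim that, for all large $k$ and all $A$,
\begin{equation}\label{isop}
v\le N_k\big(F+e_k(u)\big).
\end{equation}

By Proposition \ref{step}, $(1-\Lambda_j^{-1})e_j(u)\le e_{j+1}(u)+N_j(F+\rho_j^d)$ for all $j\ge k_1$, where $k_1$ does not depend on $u$. We may assume $\prod_{j\ge k_1}(1-\Lambda_j^{-1})\ge1/2$. Iterating, we find a number $N$ of the form $N_k$ such that
\begin{equation}\label{iterate}
e_j(u)\le2e_k(u)+NF+N\rho_j^d\qquad\text{for all }j\ge k_1 .
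\end{equation}
For $j>k$ this is just the monotonicity of $e_j$. Assume $v>0$, and let $j$ be the first integer with $\rho_j\le v^{1/d}/N^2$. If $k$ is large then $j\ge k_1$, whatever $v$ is. Since $\sqrt{t_j}\ge\rho_j>v^{1/d}/(2N^2)$, Lemma \ref{heat} gives $e_j(u)\ge cv/N^2$. On the other hand $N\rho_j^d\le v/N^3$, because $d\ge2$. So the last term of \eqref{iterate} can be absorbed, and \eqref{isop} follows.

The means of $u_i$ and $u_{i+1}$ differ by at most $F$, so $\min(\mu(A),1-\mu(A))\le v+qF$. Let $\mathsf KW=\frac13(W\circ G+W\circ G^{-1}+H_{t_k}W)$, where $H_{t_k}$ acts in the variable $x$. Then
\[
\la(1-\mathsf K)W,W\ra=\tfrac13\big(\norm{W\circ G-W}^2+\la W-H_{t_k}W,W\ra\big).
\]
By \eqref{isop}, Cheeger's inequality applies with $h=1/N_k$. For $W(x,i)=\bar z^{\,i}w(x)$ it gives the Lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{noeigen}]
We show that an approximate eigenvalue is close to a root of unity of bounded order. Let $\zeta$ be a function with $|\zeta|=1$, and let $|z|=1$. We apply Proposition \ref{step} with $\R^2=\mathbb C$ and $O=\bar z$, and sum over the levels. Since $\sum_j(\Lambda_j^{-1}+N_j\rho_j^d)<\infty$, there is $k_2$ such that
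\begin{equation}\label{compact}
e_{k_2}(\zeta)\le\tfrac1{32}+N_k\cD_{k,z}(\zeta)\qquad\text{for all }k\ge k_2\text{ and all such }\zeta,z .
\end{equation}
The operator $H=H_{t_{k_2}}$ is compact. So there is $q_0$ such that, among any $q_0+1$ unit vectors of $L^2$, two have images under $H$ at distance at most $1/2$. Let $N$ be a value of $N_k$ which serves in \eqref{compact}, and in Lemma \ref{roots} for all $q\le q_0$.

Let $w\in L^2_0$ be a unit vector and $\kappa=\cD_{k,z}(w)$. Suppose that $\kappa\le N^{-3}$. As $\cD_{k,1}(|w|)\le\kappa$, Lemma \ref{roots} with $q=1$ shows that $|w|$ is within $N\kappa$ of its mean in $L^2$, hence within $2N\kappa$ of $1$. Let $\zeta=w/|w|$, with $\zeta=1$ where $w=0$. Then $\norm{\zeta-w}\le2N\kappa$, so $\cD_{k,z}(\zeta)\le7N\kappa$. The $i$-th power is $i$-Lipschitz on the unit circle, and therefore
\[
\cD_{k,z^i}(\zeta^i)\le7q_0N\kappa\qquad(0\le i\le q_0).
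\]
For large $k$, \eqref{compact} and \eqref{spectral} give $\norm{\zeta^i-H\zeta^i}\le1/4$. So two of these powers are at distance at most $1$, which means that $\operatorname{Re}\int\zeta^q\,dm\ge1/2$ for some $1\le q\le q_0$. Hence
\[
\tfrac12|1-z^q|\le\Big|\int(U\zeta^q-z^q\zeta^q)\,dm\Big|\le7q_0N\kappa .
\]
There is thus a $q$-th root of unity $z'$ with $|z-z'|\le CN\kappa$. Lemma \ref{roots} yields $1\le N\cD_{k,z'}(w)\le CN^2\kappa\le C/N$, which is false for large $k$. So $\kappa>N^{-3}$.
\end{proof}

\section{Decay of Correlations.}\label{s.mix}

It remains to return from the chain to the map. Fix $l$ and $\alpha$; the constants may depend on them.

\begin{lemma}\label{quench}
Almost surely, for all large $k$, all times $0\le n_1,\dots,n_l\le\exp(k^{9/20})$ and all functions with $\norm{\varphi_i}_{C^\alpha}\le1$, the chain of level $k$ satisfies
\[
\Big|\int\prod_i\varphi_i\circ g^{n_i}\,dm-\E\prod_i\varphi_i(X_{n_i})\Big|\le e^{-ck},
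\]
where the expectation is over the chain only.
\end{lemma}

\begin{proof}
Put $T=\lceil\exp(k^{9/20})\rceil$. Partition $M$ into at most $C\rho_k^{-d/(4l)}$ sets of diameter at most $\rho_k^{1/(4l)}$. Up to an error $C\rho_k^{\alpha/(4l)}$, we may replace the $\varphi_i$ by functions bounded by $1$ and constant on these sets.

For elements $A_1,\dots,A_l$ of the partition let $\Gamma=m(\bigcap_ig^{-n_i}A_i)$. By Lemma \ref{level}, changing one variable of level $k$ modifies $g$ only on a set of volume $C\rho_k^d$, so it changes $\Gamma$ by at most $CT\rho_k^d$. There are at most $C\rho_k^{-d}$ such variables. Revealing them one at a time and using the orthogonality of martingale increments, we get $\E_k|\Gamma-\E_k\Gamma|^2\le CT^2\rho_k^d$. So the sum of $|\Gamma-\E_k\Gamma|$ over all choices of sets and times has expectation at most $CT^{l+1}\rho_k^{d/4}$.

By Corollary \ref{chain}, replacing $\E_k\Gamma$ by the corresponding probability for the chain costs in total at most $2\E_km(\Rec(T,C_0\rho_k))$. By Proposition \ref{returns}, this has expectation at most $\rho_k^d\exp(Ck^{9/10})$. Both expectations are exponentially small in $k$, and we conclude by Markov's inequality and the Borel--Cantelli lemma.
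\end{proof}

\begin{proposition}\label{cluster}
Almost surely there is $C$ with the following property. Let $n_1\le\dots\le n_l$ and $1\le s<l$, and suppose that $n=n_{s+1}-n_s\ge1$ and $n_l-n_1\le n^2$. Then, if $\norm{\varphi_i}_{C^\alpha}\le1$,
\[
\Big|\int\prod_{i\le l}\varphi_i\circ g^{n_i}\,dm-\int\prod_{i\le s}\varphi_i\circ g^{n_i}\,dm\int\prod_{i>s}\varphi_i\circ g^{n_i}\,dm\Big|\le Ce^{-(\log n)^\nu}.
\]
\end{proposition}

\begin{proof}
We may assume that $n_1=0$ and that $n$ is large. Take $k=\lceil(\log n)^{5\nu/4}\rceil$. As $\nu\ge2$, we have $k^{9/20}\ge(\log n)^{9/8}\ge\log(n^2)$. By Lemma \ref{quench}, the three integrals may be replaced by expectations for the chain, with an error $Ce^{-ck}$. By the Markov property, the resulting covariance is bounded by the norm of $P_k^n$ on $L^2_0$. Now $N_k\le\exp(C(\log n)^{5/6})\le\sqrt n$, so this norm is at most $2^{1-\sqrt n}$ by Corollary \ref{gap}.
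\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Almost surely Proposition \ref{cluster} holds for all $l$ and all rational $\alpha$. It applies at the largest gap of any $l$ times, as soon as this gap is at least $l$. Rapid mixing follows by induction on $l$.

Let $\varphi$ be H\"older of zero mean and let $S_n=\sum_{0\le j<n}\varphi\circ g^j$. We use the classical method of cumulants. The joint cumulant of $\varphi\circ g^{n_1},\dots,\varphi\circ g^{n_l}$ is a polynomial in the moments of the subfamilies, and it vanishes if all these moments factor across a fixed cut. Cut at the largest gap $n$. If $n\ge l$, Proposition \ref{cluster} applies to every subfamily which meets both sides, so the cumulant is $\mathcal O(e^{-(\log n)^\nu})$. For fixed $n_1$, this bound is summable over $n_2,\dots,n_l$.

Hence the joint cumulants of order $l$ of the variables $n^{-1/2}S_{\lfloor nt\rfloor}$ are $\mathcal O(n^{1-l/2})$, and their covariances converge to $\varsigma^2\min(t,t')$, where $\varsigma^2=\sum_{j\in\Z}\int\varphi\cdot\varphi\circ g^j\,dm$. So the finite dimensional distributions converge to those of a Brownian motion of variance $\varsigma^2$. The cases $l=2$ and $l=4$ give $\int S_n^4\,dm\le Cn^2$, which implies tightness by Kolmogorov's criterion.

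Finally $\norm{S_n}^2=n\varsigma^2+\mathcal O(1)$. If $\varsigma=0$, the functions $-\frac1n\sum_{j\le n}S_j$ have a weak limit point $\chi\in L^2$, and $\varphi=\chi\circ g-\chi$.
\end{proof}

\section{Concluding Remarks.}

Let $\pi\colon\tilde M\to M$ be a finite connected cover to which $f$ lifts. The maps $h_\omega$ lift as well, and the conclusion of Theorem \ref{main} holds for the lift of $h_\omega\circ f$. The only difference is that each variable now acts on several balls. So in Lemma \ref{level}(1), and in the definitions of new points, of $\Rec(n,s)$ and of the balls $B_y$, one uses the pseudo-distance $d(\pi x,\pi y)$. The balls $B_y$ still have volume at most $C\rho^d$. The sets $\Rec(n,s)$ are the preimages of those of $M$, so Proposition \ref{returns} applies to them. The rest of the proof is unchanged. This is what makes the diffusion non-degenerate.

\begin{proof}[Proof of Corollary \ref{chirikov}]
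In the coordinates $(x,I)$ the standard map is $(x+I+r\sin x,\,I+r\sin x)$. We have $I_n-I_0=\sum_{j<n}\varphi\circ g^j$, where $\varphi=I_1-I_0$ is a $C^1$ function on $\mathbb T^2$. The mean displacement in $I$ is additive under composition of area preserving maps. It vanishes for $\mathbf s_r$, and for each $h_Q$ because $h_Q$ is supported in a disc. So $\varphi$ has zero mean, and the invariance principle applies.

If the variance were zero, we would have $\varphi=\chi\circ g-\chi$ with $\chi\in L^2(\mathbb T^2)$. On the double cover $\R/2\pi\Z\times\R/4\pi\Z$, the function $e^{i(I-\chi)/2}$ would then be invariant. It changes sign under $I\mapsto I+2\pi$, so it is not constant. This contradicts the mixing of the lift.
\end{proof}

The rate in Theorem \ref{main} cannot be made exponential. Suppose that an area preserving $C^1$ map has an elliptic periodic orbit, which is an open condition. For every $\epsilon>0$, a ball of radius $ce^{-\epsilon n}$ centered on this orbit stays for $n$ iterates in a fixed small neighborhood of it. A bump of Lipschitz norm one on this ball then has correlation at least $ce^{-3\epsilon n}$ in absolute value, at time $n$, with a fixed non-negative function vanishing on the neighborhood.

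By KAM theory the Theorem is false for perturbations which are small in a sufficiently high $C^r$ topology. We do not know whether polynomial mixing is prevalent in $C^{1+\alpha}$ for small $\alpha$. Our proof fails there at Proposition \ref{returns}: the descent loses a power of $\Lambda_k$ each time the length of the loop is halved, which is too much when $\Lambda_k$ grows exponentially. We also do not know whether the maps $h_\omega\circ f$ are almost surely Bernoulli.

\begin{thebibliography}{COSY26}

\bibitem[AC11]{AC} F. Abdenur and S. Crovisier, \emph{Transitivity and topological mixing for $C^1$ diffeomorphisms}, arXiv:1111.4206.

\bibitem[ABW09]{ABW} A. Avila, J. Bochi and A. Wilkinson, \emph{Nonuniform center bunching and the genericity of ergodicity among $C^1$ partially hyperbolic symplectomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[ACW16]{ACW} A. Avila, S. Crovisier and A. Wilkinson, \emph{Diffeomorphisms with positive metric entropy}, Publ. Math. IH\'ES 124 (2016).

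\bibitem[BC14]{BC} P. Berger and P. D. Carrasco, \emph{Non-uniformly hyperbolic diffeomorphisms derived from the standard map}, Comm. Math. Phys. 329 (2014).

\bibitem[BXY17]{BXY} A. Blumenthal, J. Xue and L.-S. Young, \emph{Lyapunov exponents for random perturbations of some area-preserving maps including the standard map}, Ann. of Math. 185 (2017).

\bibitem[BC04]{BoC} C. Bonatti and S. Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. 158 (2004).

\bibitem[Bow75]{Bow} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[COSY26]{COSY} P. D. Carrasco, D. Obata, R. Saghin and J. Yang, \emph{Expanding on average diffeomorphisms}, arXiv:2610.25559.

\bibitem[CLY81]{CLY} S. Y. Cheng, P. Li and S.-T. Yau, \emph{On the upper estimate of the heat kernel of a complete Riemannian manifold}, Amer. J. Math. 103 (1981).

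\bibitem[Chi79]{Ch} B. V. Chirikov, \emph{A universal instability of many-dimensional oscillator systems}, Phys. Rep. 52 (1979).

\bibitem[DD24]{DD} J. DeWitt and D. Dolgopyat, \emph{Expanding on average diffeomorphisms of surfaces: exponential mixing}, arXiv:2410.08445.

\bibitem[DP02]{DP} D. Dolgopyat and Ya. Pesin, \emph{Every compact manifold carries a completely hyperbolic diffeomorphism}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem[Dua94]{Du} P. Duarte, \emph{Plenty of elliptic islands for the standard family of area preserving maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 11 (1994).

\bibitem[HSY92]{HSY} B. Hunt, T. Sauer and J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[KH07]{KH} V. Kaloshin and B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).

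\bibitem[Kar99]{Kar} D. Karger, \emph{Random sampling in cut, flow, and network design problems}, Math. Oper. Res. 24 (1999).

\bibitem[Kat79]{Ka} A. Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979).

\bibitem[KP79]{KP} H. Kesten and G. Papanicolaou, \emph{A limit theorem for turbulent diffusion}, Comm. Math. Phys. 65 (1979).

\bibitem[KV86]{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986).

\bibitem[LS88]{LS} G. Lawler and A. Sokal, \emph{Bounds on the $L^2$ spectrum for Markov chains and Markov processes: a generalization of Cheeger's inequality}, Trans. Amer. Math. Soc. 309 (1988).

\bibitem[LY86]{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem[Oba20]{Ob} D. Obata, \emph{On the stable ergodicity of Berger--Carrasco's example}, Ergodic Theory Dynam. Systems 40 (2020).

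\bibitem[Ope26]{OAI} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint, github.com/openai/math, 2026.

\bibitem[OU41]{OU} J. Oxtoby and S. Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. 42 (1941).

\bibitem[PSS22]{PSS} Ya. Pesin, S. Senti and F. Shahidi, \emph{Area preserving surface diffeomorphisms with polynomial decay of correlations are ubiquitous}, Adv. Math. (2022).

\bibitem[Sli26]{Sl} S. Slijep\v{c}evi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.

\bibitem[Wei21]{Wei} D. Wei, \emph{Diffusion and mixing in fluid flow via the resolvent estimate}, Sci. China Math. 64 (2021).

\end{thebibliography}

\end{document}
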